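\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\E{\mathcal E}
\def\K{\mathcal K}
\def\F{\mathcal F}
\def\T{\mathsf T}
\def\sL{\mathsf L}
\def\id{\mathrm{id}}
\def\bS{\overline\Sigma}
\newcommand{\eps}{\varepsilon}
\title{Well-posedness for the mean curvature flow of non-regular surface clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct smooth mean curvature flows with triple junctions from clusters that violate the junction conditions, in every dimension and codimension. The initial sheets meet along closed edges at arbitrary nonzero angles, which may vary along the edge. For three sheets no further hypothesis on the angles is needed, and $C^1$ regularity suffices. For any number of sheets, each smooth choice of self-expanding networks in the normal spaces of the edge produces a flow, and this flow is unique in a scaling-critical class. New sheets may appear instantaneously. Small Lipschitz perturbations of the data are allowed, and near a straight edge the flow is global. The proofs rest on a time-weighted Schauder estimate whose frozen problem is the linearized flow about an expanding cylinder.
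\end{abstract}

\section{Introduction}
\subsection*{Background and formulation of the problem}

Let $d\ge2$ and $N\ge1$. A \emph{smooth cluster} $\Sigma$ is given by a $d$-manifold $M$ with boundary, a smooth proper immersion $\phi:M\to\R^{d+N}$, and a locally constant \emph{tension} $\sigma:M\to(0,\infty)$. We require that $\phi|_{\partial M}$ be a finite covering of an embedded $(d-1)$-manifold $\Gamma$, called the \emph{edge}, and that $\phi$ embed the interior of $M$ into $\R^{d+N}\setminus\Gamma$. We also require that, for each $y\in\Gamma$, the inward unit conormals $\nu(q)$, $q\in\phi^{-1}(y)$, be distinct. These vectors, with their tensions, form the \emph{fan} at $y$. The components of $M$ are the \emph{sheets}.

A cluster is \emph{regular} if every fan consists of three vectors with $\sum\sigma_i\nu_i=0$. For equal tensions this is the $120^\circ$ condition. A \emph{regular flow} is a smooth family $(\Sigma_t)_{0<t\le T}$ of clusters, with three sheets along each edge, whose parametrizations $X$ satisfy
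\begin{equation}\label{mcf}
(\partial_tX)^\perp=\mathbf H\quad\text{on the sheets},\qquad
\sum_{i=1}^3\sigma_i\nu_i=0\quad\text{on the edge}.
\end{equation}
The problem is to find a regular flow that starts from a cluster which is not regular.

For curves in the plane the answer is known. Regular networks were treated in \cite{BR,MNT}. Schn\"urer and Schulze \cite{SS} found the self-expanding solution that emerges from three half-lines. Mazzeo and S\'aez \cite{MS} allowed any number of half-lines, by viewing expanders as geodesic networks of a negatively curved metric. Ilmanen, Neves and Schulze \cite{INS} then proved short-time existence for non-regular networks. Lira, Mazzeo, Pluda and S\'aez \cite{LMPS} gave a second proof.

For $d\ge2$, regular initial clusters were treated by Freire \cite{Fr}, by Depner, Garcke and Kohsaka \cite{DGK}, and by Schulze and White \cite{SW}. Weak solutions exist in codimension one for much rougher data \cite{KT,ST1}, but these constructions do not determine the structure of the junctions. The regularity theorems in \cite{SW,ST2} concern flows close to a static balanced junction. Expanders emerging from exact cones in $\R^3$ are studied in \cite{Li}. Hensel and Laux \cite[Introduction]{HL} record the construction of regular solutions from non-regular surface clusters as open, and note that the planar gluing does not immediately carry over. We solve this problem for triple edges with arbitrary angles. For edges of higher multiplicity we reduce it to a choice of one-dimensional expanders.

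Our starting point is the work of Chen, Hu and Nguyen \cite{CHN} on the Dirichlet problem for graphical mean curvature flow, which carries the critical theory of Koch and Lamm \cite{KL} up to a boundary. They use H\"older norms with the time weights dictated by scaling, freeze coefficients to reach a model problem, and perturb around a smooth profile. In their half-space theorem the admissible Lipschitz perturbation is independent of the profile, whose higher norms determine the lifespan. We apply this scheme with a profile that becomes singular as $t\downarrow0$. Related gluing and stability results for Ricci flow are in \cite{DL,GS,La}.

\subsection*{Main results}

An \emph{expander} is a finite, properly embedded network $\E\subset\R^{N+1}$ with the following properties. Its curves carry tensions and have curvature vector $k=x^\perp/2$. Its vertices are trivalent, with distinct tangents satisfying $\sum\sigma_i\nu_i=0$. Its ends are asymptotic to distinct rays from the origin, whose directions form the fan of $\E$. Then $\sqrt t\,\E\times\R^{d-1}$ is a regular flow.

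An expander is determined by its vertices and by initial conditions for its curves. Continuity, smoothness and compactness of families refer to these finitely many data, with locally constant combinatorial type and tensions.

Fix $\alpha\in(0,1)$. We write $\|u\|_T$ for the supremum of the parabolic $C^{2+\alpha}$ norms of $t^{-1/2}u$ at scale $\sqrt t$, $0<t\le T$; see Section~\ref{sec2.1}. A flow is \emph{$\eps$-close} to a family $\bS_t$ if it has the form $(\id+u(\cdot,t))(\bS_t)$, with $u$ continuous across the edges and $\|u\|_T\le\eps$. For a Lipschitz map $f_0:\R^{d+N}\to\R^{d+N}$, we denote by $f_t$ its standard mollification at scale $\sqrt t$.

\begin{theorem}[Straight edges]\label{thm1}
Let $\E$ be an expander and let $\mathcal C$ be the union of its asymptotic rays. There are $\eps_0,\eps_1,C>0$ with the following properties. Let $\|\nabla f_0\|_{L^\infty}\le\eps_0$ and $\Sigma_0=(\id+f_0)(\mathcal C\times\R^{d-1})$.
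\begin{enumerate}
\item Exactly one regular flow $(\Sigma_t)_{t>0}$ is $\eps_1$-close to $(\id+f_t)(\sqrt t\,\E\times\R^{d-1})$. Its Hausdorff distance to $\Sigma_0$ and its second fundamental form satisfy
\begin{equation}\label{bounds}
\operatorname{dist}_H(\Sigma_t,\Sigma_0)\le C\sqrt t,\qquad |A|\le Ct^{-1/2}.
\end{equation}
\item If $f_0$ is positively homogeneous of degree one, then $\Sigma_t=\sqrt t\,\Sigma_1$. If $f_0(x)=o(|x|)$ at infinity, then $t^{-1/2}\Sigma_t\to\E\times\R^{d-1}$ as $t\to\infty$, locally in $C^2$ on each sheet.
\end{enumerate}
\end{theorem}

A \emph{resolution} of a cluster is a smooth family of expanders $\E(y)\subset(T_y\Gamma)^\perp$, $y\in\Gamma$, such that $\E(y)$ has the same fan as the cluster at $y$.

\begin{theorem}[Compact clusters]\label{thm2}
Let $\K$ be a compact set of expanders. There are $\eps_0,\eps_1,C>0$, depending only on $d,N,\alpha,\K$, with the following properties. Let $\Sigma$ be a compact smooth cluster with a resolution whose members are linearly isometric to elements of $\K$. Let $\|\nabla f_0\|_{L^\infty}\le\eps_0$ and $\Sigma_0=(\id+f_0)(\Sigma)$.
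\begin{enumerate}
\item For some $T>0$ independent of $f_0$, there is a regular flow $(\Sigma_t)_{0<t\le T}$ satisfying \eqref{bounds}. It is the only regular flow that is $\eps_1$-close to $(\id+f_t)(\bS_t)$, where $\bS_t$ is the explicit profile of Section~\ref{sec4.1}.
\item If $f_0=0$, then $\Sigma_t\to\Sigma$ as varifolds when $t\downarrow0$. Moreover, for each $y\in\Gamma$,
\[
t^{-1/2}(\Sigma_t-y)\longrightarrow\E(y)\times T_y\Gamma
\]
locally in $C^2$ on each sheet.
\end{enumerate}
\end{theorem}

In the next statement no resolution is assumed. A \emph{$C^1$ cluster} is the image of a smooth cluster under a $C^1$ diffeomorphism of $\R^{d+N}$.

\begin{corollary}[Arbitrary angles]\label{cor}
\leavevmode
\begin{enumerate}
\item Let $\Sigma_0$ be a compact $C^1$ cluster. Suppose that each fan has either three elements whose tensions satisfy the strict triangle inequalities, or two elements of equal tension. Then there is a regular flow satisfying \eqref{bounds} for a short time.
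\item Let $N=1$ and $\sigma\equiv1$. The same conclusion holds for every compact smooth cluster such that $\partial M\to\Gamma$ is, over each component of $\Gamma$, a trivial covering of degree at least two.
\item Let $\Sigma_0$ be the union of two closed smooth embedded hypersurfaces which intersect, always at angles in $(60^\circ,120^\circ)$, and let $\sigma\equiv1$. At least four different regular flows start from $\Sigma_0$. In two of them a new sheet opens along the intersection.
\end{enumerate}
\end{corollary}

\begin{remark}
The strict triangle inequalities are necessary for a regular junction with the given tensions to exist. For any number of sheets, resolutions also exist whenever the fans stay close to the fan of a fixed expander in some orthonormal frame of the normal bundle; see Lemma~\ref{exist}(3). This applies to the planar expanders of \cite{MS}.
\end{remark}

\begin{remark}[Scope]
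We do not treat initial vertices, where several edges meet, or resolutions whose combinatorial type changes along a connected edge. For four or more sheets, the flows in Corollary~\ref{cor}(2) use disconnected expanders and may join complementary regions. Uniqueness is proved only in the stated class, and not among weak solutions.
\end{remark}

\subsection*{Main ideas of the proofs}

\noindent\emph{1. Freezing along the edge.}
An incorrect angle is a defect of size one in the critical norm, so the initial cluster cannot serve as the profile. We insert $\sqrt t\,\E(y)$ in each normal space and freeze only the variable $y$. At scale $\sqrt t$ the result is close to a plane or to an expanding cylinder.

\medskip\noindent\emph{2. Parity.}
We use the parametrization of \cite{DGK}, in which the tangential displacement is determined by the trace of the normal one. At a junction, the principal part of the linearized system splits into Dirichlet and Neumann problems. This gives a Schauder estimate with the remainder $\sup t^{-1/2}|w|$.

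\medskip\noindent\emph{3. A boundary identity.}
This remainder is critical, so it does not become small on short time intervals. We remove it by a blow-up argument in the manner of \cite{Si}. The required Liouville theorem follows from an identity at the vertices of $\E$, which absorbs all curvature terms of the junction condition. The resulting coercivity is the infinitesimal form of the negative curvature used in \cite{MS}. It holds for every expander, however large the defect in the angles.

\medskip
Section~\ref{sec2} treats the local estimate and the model problem. Section~\ref{sec3} corrects approximate flows to exact ones and proves Theorem~\ref{thm1}. Section~\ref{sec4} deals with compact clusters. The facts about expanders are proved in Section~\ref{sec5}.

\section{Preliminaries}\label{sec2}

We fix a compact set $\K$ of expanders. Unless stated otherwise, constants depend only on $d,N,\alpha,\K$.

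\subsection{Notation}\label{sec2.1}
\begin{itemize}
\item $P^\top$ and $P^\perp$ are the tangential and normal projections of a sheet. On normal fields, $\nabla$ and $\Delta$ are the normal connection and its Laplacian, and $\nabla_t$ is the normal part of the time derivative along the normal motion. A triple edge is denoted by $J$, the projection onto its normal space by $P_J^\perp$, and its three sheets are indexed by $i$.

\item On a curve with $k=x^\perp/2$, arclength $s$ and unit tangent $\T$, put
\[
\rho=e^{|x|^2/4},\qquad h=\tfrac12x\cdot\T,\qquad D=\nabla_s+h,\qquad d\mu=\sigma\rho\,ds.
\]
Then $\rho'=h\rho$ and $h'=\frac12+|k|^2$.

\item A \emph{model} is a static $d$-plane, or the image under a fixed rigid motion of $\sqrt t\,\E\times\R^{d-1}$ with $\E\in\K$.

\item A smooth family $(\bS_t)_{0<t\le T}$ of clusters with triple edges, $T\le\infty$, is a \emph{$\delta$-approximate flow} if the following holds for all $t_0$ and all $x_0\in\bS_{t_0}$. In $B_{1/\delta}\times[\delta,1]$, the rescaled family $t_0^{-1/2}(\bS_{t_0t}-x_0)$ is the image of a model under a map $\id+v$ that respects sheets and tensions. Here $v$ is defined on the model in $B_{2/\delta}\times[\delta,1]$, is continuous across the edges, and has space-time $C^8$ norm at most $\delta$ on each sheet.

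\item By compactness of $\K$ and Lemma~\ref{ends}, the models have uniformly bounded geometry for $\frac12\le t\le1$. Hence there is $r_*>0$ such that, for small $\delta$, each rescaled family is covered in $B_{4r_*}\times[1-16r_*^2,1]$ by a chart with uniform $C^6$ bounds. This is either an interior chart or a \emph{junction chart}. A junction chart consists of three half-balls with Fermi coordinates $(r,y)$, where $r$ is the distance to $J$ in the sheet and $y$ is a common coordinate on $J$. In each chart, ambient distance is comparable to path distance in the cluster.

\item $[g]_{j+\alpha}$ is the supremum, over all $(x_0,t_0)$, of the parabolic $C^{j+\alpha,(j+\alpha)/2}$ norm of $g$ in these rescaled charts. Other choices of such charts give equivalent norms. For fields $u,F$ on the sheets and $g$ on $J$, we set
\[
\|u\|_T=[t^{-1/2}u]_{2+\alpha},\qquad \|(F,g)\|_{Y_T}=[t^{1/2}F]_\alpha+[g]_{1+\alpha}.
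\]
\end{itemize}

\subsection{The local Schauder estimate}

Let $\bS_t$ be a $\delta$-approximate flow. Let $X_T$ be the Banach space of normal fields $w$ with $\|w\|_T<\infty$ such that
\begin{equation}\label{comp}
w_i=P_i^\perp\xi\quad\text{on }J,\qquad i=1,2,3,
\end{equation}
for some $\xi$ normal to $J$. Three distinct unit vectors do not lie on one line through the origin. So the map $\iota:\xi\mapsto(P_i^\perp\xi)_i$ is injective, and $\xi$ is a linear function of the trace of $w$. Let $Y_T$ consist of the pairs $(F,g)$ of finite norm with $F$ normal to the sheets and $g$ normal to $J$. Define $(L,B):X_T\to Y_T$ by
\begin{equation}\label{LB}
\begin{aligned}
Lw&=\nabla_tw-\Delta w-\sum_{a,b}\langle A_{ab},w\rangle A_{ab},\\
Bw&=\sum_i\sigma_i\big(\nabla_{\nu_i}w_i+(\xi\cdot\nu_i)A_i(\nu_i,\nu_i)\big),
\end{aligned}
\end{equation}
where $a,b$ refer to an orthonormal tangent frame.

We use two classical facts about linear parabolic systems that satisfy the complementing condition and have uniformly H\"older coefficients; see \cite{So} and \cite[Chapter IV and Section VII.10]{LSU}. First, the $C^{2+\alpha}$ norm of a solution on a backward cylinder is bounded by its supremum and the H\"older norms of its data on a larger one. Second, the problem is solvable in $C^{2+\alpha}$ on finite time intervals, with zero initial value, if the data vanish near the initial time. The solution is obtained by patching frozen problems with a partition of unity, which requires only uniform bounds for a locally finite atlas.

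\begin{lemma}\label{local}
For small $\delta$, every $w\in X_T$ satisfies
\begin{equation}\label{sch}
\|w\|_T\le C\big(\sup t^{-1/2}|w|+\|(Lw,Bw)\|_{Y_T}\big).
\end{equation}
If $T<\infty$ and $(F,g)\in Y_T$ vanishes for small $t$, then $(Lw,Bw)=(F,g)$ for some $w\in X_T$.
\end{lemma}

\begin{proof}
In a junction chart, regard $(w_1,w_2,w_3)$ as one vector-valued function on a half-ball, with the inner product $\sum\sigma_i\langle a_i,b_i\rangle$. Let $W$ be the range of $\iota$. Choose a frame which is adapted to $W\oplus W^\perp$ on $\{r=0\}$.

Condition \eqref{comp} is the homogeneous Dirichlet condition for the $W^\perp$ components. The adjoint $\iota^*(a)=\sum\sigma_ia_i$ vanishes on $W^\perp$ and is invertible on $W$. Since $Bw=\iota^*(\partial_rw)$ up to terms of order zero, $B$ prescribes Neumann data for the $W$ components.

The three metrics agree on $\{r=0\}$. So the principal part frozen at a boundary point is the same scalar heat operator on all components. The frozen problem thus decouples into scalar Dirichlet and Neumann problems, whose kernels are given by odd and even reflection. In particular the complementing condition holds uniformly.

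The first classical fact, applied in each rescaled chart, gives \eqref{sch}. The second gives solvability, because the geometry is uniformly bounded on every interval $[t_1,T]$ with $t_1>0$.
\end{proof}

\subsection{The model problem on an expanding cylinder}

Along a solution of $k=x^\perp/2$, the linearization of $k-x^\perp/2$ acts on the normal part $\omega$ of a variation by
\begin{equation}\label{jac}
\begin{aligned}
\sL\omega&=\nabla_s^2\omega+h\nabla_s\omega+\langle k,\omega\rangle k-\tfrac12\omega\\
&=\nabla_sD\omega-(1+|k|^2)\omega+\langle k,\omega\rangle k.
\end{aligned}
\end{equation}
At a vertex we define $B\omega$ by \eqref{LB}, with $A_i(\nu_i,\nu_i)=k_i$.

\begin{lemma}\label{coer}
Consider a finite network of such curves, not necessarily embedded or trivalent. Let $\omega$ be a $C^2$ normal field with $\omega_i(p)=P_i^\perp\xi_p$ at each vertex $p$. Suppose that at each vertex either $\sum\sigma_i\nu_i=0$ or $\xi_p=0$. If $\theta$ is Lipschitz, has compact support and equals $1$ at the vertices, then
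\begin{equation}\label{green}
\int\langle\sL\omega,\omega\rangle\theta^2\,d\mu+\sum_p\rho(p)\langle B\omega(p),\xi_p\rangle
\le-\int(\theta^2-|\theta'|^2)|\omega|^2\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
At a balanced vertex $p$, orient the curves away from $p$. Then $k_i=p/2-h_i\nu_i$, and both $\sum\sigma_ih_i$ and $\sum\sigma_i\,\xi_p\cdot\nu_i$ vanish. Hence
\[
\sum\sigma_i(\xi_p\cdot\nu_i)k_i=-\sum\sigma_ih_i(\xi_p\cdot\nu_i)\nu_i=\sum\sigma_ih_i(\omega_i-\xi_p)=\sum\sigma_ih_i\omega_i.
\]
This is the boundary identity
\begin{equation}\label{bid}
B\omega=\sum\sigma_iD\omega_i.
\end{equation}
Since $D\omega_i$ is normal, it gives $\sum\sigma_i\langle D\omega_i,\omega_i\rangle=\langle B\omega,\xi_p\rangle$. This last equality also holds when $\xi_p=0$.

Now integrate the second line of \eqref{jac} by parts, using $\nabla_s(\rho\omega)=\rho D\omega$. The left side of \eqref{green} becomes
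\[
-\int\Big(\theta^2|D\omega|^2+2\theta\theta'\langle D\omega,\omega\rangle+\theta^2\big((1+|k|^2)|\omega|^2-\langle k,\omega\rangle^2\big)\Big)d\mu.
\]
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lemma}\label{liou}
On a model, if $w\in X_1$ satisfies $Lw=0$ and $Bw=0$, then $w=0$.
\end{lemma}

\begin{proof}
On a plane, $w$ solves the heat equation and $|w|\le C\sqrt t$, so $w=0$. On $\sqrt t\,\E\times\R^{d-1}$, write
\[
w(\sqrt t\,z,y,t)=\sqrt t\,\omega(z,y,\tau),\qquad z\in\E,\quad\tau=\log t\le0.
\]
The point $\sqrt t\,z$ has tangential velocity $t^{-1/2}h\T$. Therefore $\omega$ is a bounded solution of
\begin{equation}\label{resc}
\partial_\tau\omega=\sL\omega+e^\tau\Delta_y\omega,\qquad B\omega=0.
\end{equation}

We first prove decay along the ends. By Lemma~\ref{ends}, for large $R$ the set $\E\cap\{|z|\ge R\}$ consists of ends on which $|k|^2\le\frac14$. Put
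\[
\mathcal P=\partial_\tau-\partial_s^2-h\partial_s-e^\tau\Delta_y+\tfrac14.
\]
On these ends $\mathcal P|\omega|\le0$ wherever $\omega\ne0$, while $\mathcal P\rho^{-1}=(h'+\frac14)\rho^{-1}>0$. For large $K$, the function $e^{K(\tau-\tau_0)}(1+|z|^2+|y|^2)$ is also a supersolution. The maximum principle on $[\tau_0,0]$ gives, for every $\eps>0$,
\[
|\omega|\le\|\omega\|_{L^\infty}\big(e^{R^2/4}\rho^{-1}+e^{-(\tau-\tau_0)/4}\big)+\eps e^{K(\tau-\tau_0)}(1+|z|^2+|y|^2).
\]
Letting $\eps\to0$ and then $\tau_0\to-\infty$, we obtain $|\omega|\le C\rho^{-1}$.

Let $\psi(y)=\exp(-\sqrt{1+|y|^2})$. By the decay just proved,
\[
I(\tau)=\int_{\R^{d-1}}\int_\E|\omega|^2\,d\mu\,\psi\,dy
\]
is bounded on $(-\infty,0]$. Test \eqref{resc} with $\theta^2\psi\omega$. Use \eqref{green}, the inequality $2\langle\Delta_y\omega,\omega\rangle\le\Delta_y|\omega|^2$ and the bound $|\Delta\psi|\le C\psi$. Then let $\theta\uparrow1$ with $\|\theta'\|_{L^\infty}\to0$. The result is $I'\le(-2+Ce^\tau)I$ in the sense of distributions. Thus
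\[
I(\tau)\le e^Ce^{-2(\tau-\tau_0)}I(\tau_0),
\]
and the right side tends to zero as $\tau_0\to-\infty$.
\end{proof}

\section{Well-posedness near an approximate flow}\label{sec3}

In this section we invert $(L,B)$ uniformly in $T$, and then solve \eqref{mcf} by contraction.

\subsection{The time-weighted estimate}

\begin{lemma}\label{lin}
There are $\delta_1,C>0$ such that, on every $\delta_1$-approximate flow, $(L,B):X_T\to Y_T$ is invertible and
\begin{equation}\label{apr}
\|w\|_T\le C\|(Lw,Bw)\|_{Y_T}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that \eqref{apr} fails. Then there are $\delta_j$-approximate flows with $\delta_j\to0$, and fields $w_j$ of norm one with $\|(Lw_j,Bw_j)\|\to0$. By \eqref{sch}, there are points with $|w_j(x_j,t_j)|\ge c\sqrt{t_j}$. Rescale so that $(x_j,t_j)=(0,1)$. The norms are invariant under this operation.

The rescaled families are $\delta_j$-close to models on $B_{1/\delta_j}\times[\delta_j,1]$. A subsequence of these models converges locally smoothly for $0<t\le1$. If they are cylinders whose axes stay at bounded distance from the origin, the limit is an expanding cylinder, by compactness of $\K$. Otherwise the limit is a single static plane, by Lemma~\ref{ends} and the uniform separation of the asymptotic directions.

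By the Arzel\`a--Ascoli theorem, a subsequence of $w_j$ converges locally, with two space derivatives and one time derivative, to some $w\in X_1$ on the limit model. It satisfies $Lw=0$, $Bw=0$ and $|w(0,1)|\ge c$ on one of the sheets. This contradicts Lemma~\ref{liou}, and \eqref{apr} follows.

To prove surjectivity, let $T<\infty$ and $(F,g)\in Y_T$. Take a smooth $\vartheta$ with $\vartheta=0$ on $[0,1]$ and $\vartheta=1$ on $[2,\infty)$. The data $\vartheta(jt)(F,g)$ are bounded in $Y_T$, uniformly in $j$. Lemma~\ref{local} provides solutions, \eqref{apr} bounds them, and a subsequence converges locally to a solution with data $(F,g)$. For $T=\infty$, the solutions on finite intervals agree by \eqref{apr}.
\end{proof}

\subsection{The nonlinear problem}

\begin{proposition}\label{main}
There are $\delta_0,\eps_1,C>0$, with $C\delta_0\le\eps_1$, such that the following holds for every $\delta$-approximate flow $\bS_t$ with $\delta\le\delta_0$. There is a regular flow that is $C\delta$-close to $\bS_t$, and it satisfies $|A|\le Ct^{-1/2}$. Every $C^{2+\alpha}$ solution of \eqref{mcf} that is $\eps_1$-close to $\bS_t$ is a reparametrization of this flow.
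\end{proposition}

\begin{proof}
\textbf{Step 1: The equation.}
Let $r$ be the distance to the boundary within a sheet of $\bS_t$, and let $\pi$ be the nearest-point projection onto that boundary. Put $\chi=\chi_0(r/(r_*\sqrt t))$, where $\chi_0$ is smooth, equals $1$ near $0$ and vanishes on $[1,\infty)$. For $w\in X_T$ and $\xi$ as in \eqref{comp}, define
\[
Ew=w+\chi P^\top(\xi\circ\pi).
\]
On $J$ we have $Ew=\xi$ on all three sheets, so $Ew$ is continuous across $J$. Also $\|Ew\|_T\le C\|w\|_T$. Put $G(X)=(\partial_tX)^\perp-\mathbf H(X)$ and
\[
\F(w)=\Big(P^\perp G(\id+Ew),\ P_J^\perp\sum_i\sigma_i\nu_i(\id+Ew)\Big),
\]
where the outer projections are those of $\bS_t$. For small $\|w\|_T$ they are injective on the corresponding normal spaces of the displaced cluster. So $\F(w)=0$ is equivalent to \eqref{mcf}.

Consider a variation $u$ of $\bS_t$. Its normal part changes $P^\perp G$ by $Lu^\perp$, by the usual formula for the variation of $\mathbf H$. Its tangential part is an infinitesimal reparametrization and contributes $\nabla_{u^\top}G(\id)$. The variation of $P_J^\perp\nu_i$ is
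\[
P_i^\perp\partial_{\nu_i}u=\nabla_{\nu_i}u^\perp+A_i(\nu_i,u^\top).
\]
For $u=Ew$ we have $u^\top=(\xi\cdot\nu_i)\nu_i$ on $J$. Consequently
\[
\F'(0)w=\big(Lw+\nabla_{(Ew)^\top}G(\id),\ Bw\big).
\]
The models solve \eqref{mcf}. Hence $\|\F(0)\|_{Y_T}\le C\delta$ and $\|\F'(0)-(L,B)\|\le C\delta$.

In a rescaled chart, $G$ is a smooth function of $\partial X,\partial^2X,\partial_tX$, and $\nu_i$ is a smooth function of $\partial X$. Since the H\"older spaces are algebras, $\F''$ is uniformly bounded on a fixed ball of $X_T$.

\medskip\noindent\textbf{Step 2: Contraction.}
By Lemma~\ref{lin}, the map
\[
\mathcal Sw=w-(L,B)^{-1}\F(w)
\]
satisfies $\|\mathcal S0\|_T\le C\delta$, and its Lipschitz constant on the ball of radius $\varrho$ is at most $C(\delta+\varrho)$. Fix $\varrho$ small, and then take $\delta_0$ small. Then $\F$ has exactly one zero $w$ in this ball, and $\|w\|_T\le C\delta$. The curvature bound follows.

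The field $u=Ew$ is $C\delta$-Lipschitz in space for the ambient distance. For points at distance at most $r_*\sqrt t$ this follows from the gradient bound in a chart. For other points it follows from $|u|\le C\delta\sqrt t$. Thus $\id+u$ is injective, and its image is a cluster with triple edges.

\medskip\noindent\textbf{Step 3: Smoothness.}
Work in a junction chart, with the frame of Lemma~\ref{local}. Constants in this step may depend on higher derivatives of $\bS_t$, except for those multiplying $\delta$. Let $w^\lambda$ be a difference quotient of $w$ in $y$, or a backward one in $t$. It satisfies \eqref{comp} and
\[
(L,B)w^\lambda=\mathcal R^\lambda w^\lambda+(F^\lambda,g^\lambda).
\]
The data $(F^\lambda,g^\lambda)$ come from the smooth dependence of $\F$ on $(y,t)$ and are bounded in $C^\alpha\times C^{1+\alpha}$. The linear differential operator $\mathcal R^\lambda$ acts on $w^\lambda$ and on its trace at $r=0$. It has the same orders as $(L,B)$, and its coefficients are $O(\delta)$ in the corresponding H\"older norms.

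The projection $(r,y,t)\mapsto(0,y,t)$ maps every half-cylinder centered on $\{r=0\}$ into itself. So $\mathcal R^\lambda w^\lambda$ is absorbed in the local Schauder estimate by the usual iteration over nested half-cylinders. As $w^\lambda$ is bounded, we get $\partial_yw,\partial_tw\in C^{2+\alpha}$ on a smaller half-cylinder.

Higher derivatives in $(y,t)$ solve the same linearized system, with data depending on the derivatives already estimated. By induction they all belong to $C^{2+\alpha}$, with no further restriction on $\delta$. In particular $\xi$ is smooth. The equation can be solved for $\partial_r^2w$, and this gives all normal derivatives recursively. Away from $J$, the equation is now a local quasilinear parabolic system with smooth coefficients, so interior regularity applies.

\medskip\noindent\textbf{Step 4: Uniqueness.}
Let $X'=\id+u'$ solve \eqref{mcf}, with $\|u'\|_T\le\eps_1$. We apply the implicit function theorem twice in the rescaled charts, after extending the sheets and $u'$ slightly across $\{r=0\}$.

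For $x\in J$, there is a unique nearby $\Phi(x)\in J$ such that $\xi'(x):=X'(\Phi(x))-x$ is normal to $J$ at $x$. For $x$ in a sheet, there is then a unique nearby point $\Phi(x)$ of the extended sheet with
\[
P_x^\top\big(X'(\Phi(x))-x-\chi\,\xi'(\pi x)\big)=0.
\]
For $x\in J$ the first point solves the second equation, so the two definitions agree. In the charts, $\Phi-\id$ is $O(\eps_1)$ in $C^{2+\alpha}$. Since $\Phi$ preserves $\{r=0\}$, it is a diffeomorphism of each sheet at each time.

The field $w'=P^\perp(X'\circ\Phi-\id)$ satisfies \eqref{comp} with $\xi'$. Moreover $X'\circ\Phi=\id+Ew'$ and $\|w'\|_T\le C\eps_1$. Equation \eqref{mcf} is invariant under reparametrization, so $\F(w')=0$. If $C\eps_1\le\varrho$, then $w'=w$. Finally we decrease $\delta_0$ so that $C\delta_0\le\eps_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}

\begin{lemma}\label{rough}
For each small $\delta$ there is $\eps(\delta)>0$ such that, if $\bS_t$ is $\delta/4$-approximate and $\|\nabla f_0\|_{L^\infty}\le\eps(\delta)$, then $(\id+f_t)(\bS_t)$ is $\delta$-approximate.
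\end{lemma}

\begin{proof}
Let $\eps=\|\nabla f_0\|_{L^\infty}<\frac12$. Then $\id+f_t$ is a diffeomorphism, and
\begin{equation}\label{moll}
|f_t-f_0|\le C\eps\sqrt t,\qquad|\partial_t^a\nabla^bf_t|\le C_{a,b}\,\eps\,t^{(1-b-2a)/2}\quad(a+b\ge1).
\end{equation}
Hence $t_0^{-1/2}\big(f_{t_0t}(x_0+\sqrt{t_0}\,x)-f_{t_0}(x_0)\big)$ has $C^8$ norm at most $C(\delta)\eps$ on $B_{4/\delta}\times[\delta,1]$. Composing with the map $\id+v$ in the definition of an approximate flow proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $\K=\{\E\}$, fix a small $\delta\le\delta_0$, and let $\eps_0=\eps(\delta)$. The cylinder itself is $\delta/4$-approximate with $T=\infty$. Lemma~\ref{rough}, Proposition~\ref{main} and \eqref{moll} give (1).

By uniqueness, $\lambda^{-1}\Sigma_{\lambda^2t}$ is the flow associated with $f_0^\lambda=\lambda^{-1}f_0(\lambda\,\cdot)$. This proves the assertion for homogeneous $f_0$.

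If $f_0(x)=o(|x|)$, then $f_0^\lambda\to0$ locally uniformly as $\lambda\to\infty$. The profiles therefore converge locally smoothly to the cylinder for $t>0$. The corrections have norm at most $C\delta$, so every sequence of the rescaled flows has a subsequence converging locally in $C^2$. The limit is a $C^{2+\alpha}$ solution that is $\eps_1$-close to the cylinder, because $\delta$ is small. By Proposition~\ref{main} it is the cylinder.
\end{proof}

\section{Well-posedness for compact clusters}\label{sec4}

It remains to construct an approximate flow from a resolution. The curvature of the cluster and the variation of its angles affect only the lifespan.

\subsection{Construction of the profile}\label{sec4.1}

Use geodesic collar coordinates $(q,r)\in\partial M\times[0,3r_0]$, and write
\[
\phi(q,r)=\phi(q)+r\nu(q)+R(q,r),\qquad R=O(r^2).
\]
By Lemma~\ref{ends}, there is $s_0$ such that $\E(y)\cap\{|z|\ge s_0\}$ consists of one curve $\gamma_q$ for each $q\in\phi^{-1}(y)$. In this subsection we parametrize it by the radius, so that $|\gamma_q(s)|=s$. The difference $\gamma_q(s)-s\nu(q)$ and all its derivatives in $(q,s)$ are $O(e^{-s})$.

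Choose smooth cutoffs $\eta$ and $\zeta$ with
\[
\eta=1\text{ on }[0,r_0],\quad\eta=0\text{ on }[2r_0,\infty),\qquad
\zeta=1\text{ on }[0,2s_0],\quad\zeta=0\text{ on }[3s_0,\infty).
\]
For small $t$, let $\bS_t$ be the union of three sets. The first is the core
\[
\{y+\sqrt t\,z:\ y\in\Gamma,\ z\in\E(y),\ |z|\le2s_0\}.
\]
The second is the image of $\{s_0\sqrt t\le r\le3r_0\}$ under
\begin{equation}\label{prof}
(q,r)\longmapsto\phi(q,r)+\eta(r)\sqrt t\,\big(\gamma_q(s)-s\nu(q)\big)-\zeta(s)R(q,r),\qquad s=r/\sqrt t.
\end{equation}
The third is the image under $\phi$ of the complement of the collar.

For $s_0\le s\le2s_0$, the expression \eqref{prof} equals $\phi(q)+\sqrt t\,\gamma_q(s)$. For $r\ge2r_0$ it equals $\phi$. So the pieces fit together smoothly, and $\operatorname{dist}_H(\bS_t,\Sigma)\le C\sqrt t$.

\begin{lemma}\label{profile}
For each small $\delta$ there is $T(\delta)>0$, depending also on $\Sigma$ and its resolution, such that $\bS_t$ is a $\delta$-approximate flow on $(0,T(\delta)]$.
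\end{lemma}

\begin{proof}
Constants in this proof may depend on $\Sigma$ and its resolution. Let $S$ be large, let $x_0\in\bS_{t_0}$, and consider the region $B(x_0,4\sqrt{t_0}/\delta)\times[\delta t_0,t_0]$.

Suppose first that $\operatorname{dist}(x_0,\Gamma)\ge S\sqrt{t_0}$. Collar points in the region have $s\ge S/2$, so the last term of \eqref{prof} vanishes. After rescaling, the middle term has $C^8$ norm at most $C(\delta)e^{-S/4}$. The cluster is compact and its conormals are distinct, so different local sheets near $x_0$ are at least $cS\sqrt{t_0}$ apart when $t_0$ is small. Thus only one local sheet enters the region if $S$ is large. After rescaling, the corresponding part of $\Sigma$ converges smoothly to a plane as $t_0\to0$, uniformly in $x_0$. Fixing $S=S(\delta)$ large and then taking $t_0$ small settles this case.

Suppose next that $|x_0-y_0|\le S\sqrt{t_0}$ for some $y_0\in\Gamma$. The region then involves only $|y-y_0|\le C(\delta)\sqrt{t_0}$ and $s\le C(\delta)$, and there $\eta=1$. Use $(y-y_0)/\sqrt{t_0}$ as the variable along the edge. As $t_0\to0$, the rescaled edge converges to $T_{y_0}\Gamma$, the networks $\E(y)$ converge to $\E(y_0)$, and $t_0^{-1/2}R(q,\sqrt t\,s)$ converges to zero. These limits hold with all derivatives in the rescaled variables, uniformly in $y_0$. So for small $t_0$ the rescaled profile is $\delta$-close to a translate of $\sqrt t\,\E(y_0)\times T_{y_0}\Gamma$.

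In both cases we have described the entire profile in the region. In particular, $\bS_t$ is a cluster with triple edges.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}

Take $\eps_0=\eps(\delta_0)$ and $T=T(\delta_0/4)$. By Lemmas~\ref{profile} and~\ref{rough}, the family $(\id+f_t)(\bS_t)$ is $\delta_0$-approximate. Proposition~\ref{main} and \eqref{moll} give (1). Note that $\eps_0$ does not depend on $\Sigma$.

Now let $f_0=0$. For any $\delta\le\delta_0$, apply Proposition~\ref{main} on $(0,\min\{T,T(\delta)\}]$. By uniqueness of the fixed point, the correction $u$ has norm at most $C\delta$ on this interval. Hence $\|u\|_{T'}\to0$ as $T'\to0$. Together with the second case in the proof of Lemma~\ref{profile}, this identifies the rescaled limits.

Finally, the core has area $O(\sqrt t)$. The maps \eqref{prof} have bounded gradients and converge to $\phi$ in $C^1$ away from $\partial M$. So $\bS_t\to\Sigma$ as varifolds. The same holds for $\Sigma_t$, since $u$ and its gradient tend to zero uniformly.\qed

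\subsection{Proof of Corollary~\ref{cor}}

(1) By Lemma~\ref{exist}, each fan of the stated kind has a canonical expander, which depends smoothly on the fan. The choice commutes with linear isometries and with relabeling. So every smooth cluster with such fans has a resolution, even if its sheets are permuted along loops in $\Gamma$.

Write $\Sigma_0=\Psi(\Sigma)$, with $\Sigma$ smooth and $\Psi$ a $C^1$ diffeomorphism. Take smooth $\Psi_j\to\Psi$ in $C^1$ on a closed ball containing $\Sigma$. For large $j$ these maps are uniformly bi-Lipschitz embeddings of the ball. The fans of the smooth clusters $\Psi_j(\Sigma)$ then have uniformly separated directions. Hence their expanders lie in one compact set $\K$.

On $\Psi_j(\Sigma)$, the Lipschitz constant of $(\Psi-\Psi_j)\circ\Psi_j^{-1}$ tends to zero. Fix $j$ so that it is at most $\eps_0$, and extend this map to $f_0$ by Kirszbraun's theorem. Then $\Sigma_0=(\id+f_0)(\Psi_j(\Sigma))$, and Theorem~\ref{thm2} applies.

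\medskip
(2) Along each component of $\Gamma$ the conormals are globally labeled, and their adjacency on the circle does not change. Divide them into adjacent pairs, with one consecutive triple if their number is odd. Lemma~\ref{exist} gives an arc for each pair and a triod for the triple. We must show that these are disjoint.

Let $\gamma$ be one of the arcs. All ends of any other piece lie on one side of $\gamma$. Distinct geodesics of the metric $\widehat g$ of Section~\ref{sec5} meet at most once, and they do so transversally. So no other arc meets $\gamma$. The triod does not meet $\gamma$ either, provided its vertex lies strictly on the side of its ends.

Suppose the vertex did not lie there. Consider the signed $\widehat g$-distance to $\gamma$, positive on the side of the ends. Its derivative at the vertex would be positive along all three legs. This follows from convexity of the distance to a geodesic, or from transversality if the vertex is on $\gamma$. It contradicts $\sum\nu_i=0$. Thus the pieces form a resolution, and Theorem~\ref{thm2} applies.

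\medskip
(3) Both hypersurfaces are two-sided, so the fan $\{\pm e_1,\pm e_2\}$ is globally labeled. The two adjacent pairings in (2) give two resolutions.

Let $\beta<120^\circ$ be the angle between $e_1$ and $e_2$, and let $b=(e_1+e_2)/|e_1+e_2|$. Consider the fan $\{e_1,e_2,-b\}$ and the vector field $V$ from the proof of Lemma~\ref{exist}. By symmetry, $V$ is parallel to $b$ on $\R b$. We have $V(0)\cdot b=2\cos(\beta/2)-1>0$, and $V(ab)\cdot b<0$ for large $a$. So the triod has its vertex at $ab$ for some $a>0$.

Its third leg is straight and passes through the origin. The other two legs begin and end in $\{x\cdot b>0\}$. They stay in this half-plane, because its boundary is a geodesic. The part of the triod in $\{x\cdot b\ge0\}$, together with its image under $x\mapsto-x$, is therefore a connected expander with the bounded curve $[-ab,ab]$. It depends smoothly on $(e_1,e_2)$.

Replacing $e_2$ by $-e_2$ gives a fourth resolution, since $\beta>60^\circ$. The four flows are different by Theorem~\ref{thm2}(2).\qed

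\section{Appendix: Expanding networks}\label{sec5}

The solutions of $k=x^\perp/2$ are the geodesics of the complete metric $\widehat g=\rho^2|dx|^2$ on $\R^{N+1}$. The sectional curvature of a plane $\Pi$ at $x$ is $-\rho^{-2}(1+|P_{\Pi^\perp}x|^2/4)<0$. By the Cartan--Hadamard theorem, two distinct points are joined by a unique geodesic, which depends smoothly on them.

For $N=1$ and equal tensions, the existence results below go back to \cite{SS,MS}. We give proofs because we need general tensions, arbitrary codimension and smooth dependence.

\begin{lemma}\label{ends}
The half-geodesic with initial point $p$ and Euclidean unit tangent $v$ has an asymptotic direction $e=e(p,v)$, which is smooth in $(p,v)$. The quantity $\rho|k|$ is constant along it. If its end is parametrized by the radius $r$, then $\gamma(r)-re$ and all its derivatives in $(r,p,v)$ are $O(e^{-r})$, locally uniformly in $(p,v)$. A variation of $(p,v)$ that leaves $e$ stationary has normal part $O(\rho^{-1})$.
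\end{lemma}

\begin{proof}
Since $(|x|^2)''=4h'\ge2$, the radius eventually increases to infinity. Differentiation shows that the skew matrix $\Lambda=\rho(x\otimes\T-\T\otimes x)$ is constant. So the curve lies in a plane through the origin, and $c=\rho|x^\perp|=2\rho|k|$ is constant. Where $r$ is monotone, the polar angle $\varphi$ satisfies
\begin{equation}\label{angle}
\Big|\frac{d\varphi}{dr}\Big|=\frac{c}{r\sqrt{r^2\rho(r)^2-c^2}}.
\end{equation}
Hence, for large $r$ and a unit vector $e$,
\[
\gamma(r)=r\exp(\Theta(r)\Lambda)\,e,\qquad\Theta(r)=\int_r^\infty\frac{da}{a\sqrt{a^2\rho(a)^2-c^2}}.
\]
Both $\Lambda$ and $c^2$ are smooth in $(p,v)$. Solving for $e$ at one large radius shows that $e$ is smooth. The decay statements follow by differentiating the formula.
\end{proof}

\begin{lemma}\label{exist}
\leavevmode
\begin{enumerate}
\item Three distinct unit vectors, with tensions satisfying the strict triangle inequalities, form the fan of exactly one expanding triod.
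\item Two distinct unit vectors form the fan of exactly one complete geodesic that is symmetric under the reflection exchanging them.
\item Every expander extends to a smooth family of expanders parametrized by the nearby fans with the same tensions.
\end{enumerate}
The expanders in (1) and (2) depend smoothly on their fans.
\end{lemma}

\begin{proof}
Consider a network as in Lemma~\ref{coer}, and a variation of it through geodesics with stationary asymptotic directions. Let $\xi_p$ be the velocities of the vertices. The normal part $\omega$ of the variation satisfies $\sL\omega=0$ and $|\omega|\le C\rho^{-1}$. The variation of $\sum\sigma_i\nu_i$ at $p$ is $B\omega(p)$. Letting $\theta\uparrow1$ in \eqref{green} gives
\begin{equation}\label{nondeg}
\sum_p\rho(p)\langle B\omega(p),\xi_p\rangle\le-\int|\omega|^2\,d\mu.
\end{equation}

Apply this first to a single half-geodesic with fixed initial point. We get $\omega=0$, so the initial tangent is stationary. Thus $v\mapsto e(p,v)$ is a local diffeomorphism of the sphere. It is homotopic to $e(0,\cdot)=\id$, so it is a diffeomorphism. Denote its inverse by $v(p,e)$; it is smooth in both variables.

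We claim that, for each $\beta>0$,
\begin{equation}\label{inward}
v(p,e)\cdot\frac p{|p|}\longrightarrow-1\quad\text{as }|p|\to\infty,\ \text{uniformly for }\angle(p,e)\ge\beta.
\end{equation}
Let $m$ be the least radius on the half-geodesic, so that $c\le m\rho(m)$. The radius is monotone on at most two pieces. If $m>0$, then \eqref{angle} bounds the total change of the polar angle by
\[
\frac2m\int_0^\infty(e^{ma}-1)^{-1/2}\,da=\frac{2\pi}{m^2}.
\]
Hence $m$ and $c$ are bounded in terms of $\beta$. It follows that $|p\wedge v|=c/\rho(p)\to0$. Also $p\cdot v<0$ once $|p|>m$, because $|x|^2$ is convex along the curve. This proves \eqref{inward}.

\medskip
(1) Triods with the given fan correspond to the zeros of
\[
V(p)=\sum_i\sigma_iv(p,e_i).
\]
They are embedded, since different geodesics from one point do not meet again. For small $\beta$, any $p\neq0$ makes an angle less than $\beta$ with at most one $e_i$. So \eqref{inward} and the strict triangle inequalities give $V(p)\cdot p<0$ for large $|p|$. Thus $V$ has degree $(-1)^{N+1}$ on large balls.

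At a zero of $V$, inequality \eqref{nondeg} gives $\langle V'(p)\xi,\xi\rangle\le0$. Equality forces $\omega=0$. Then $\xi$ is parallel to three distinct unit vectors, so $\xi=0$. Every zero is therefore nondegenerate and has index $(-1)^{N+1}$. Hence there is exactly one zero, and it depends smoothly on the fan by the implicit function theorem.

\medskip
(2) Let $V(p)=v(p,e_1)+v(p,e_2)$ on the hyperplane $\Pi=(e_1-e_2)^\perp$. By symmetry $V$ is tangent to $\Pi$, and its zeros correspond to the symmetric geodesics. By \eqref{inward}, $V$ points inward on large spheres. At a zero the geodesic is orthogonal to $\Pi$, so \eqref{nondeg} shows that $V'$ is negative definite on $\Pi$. The degree argument of (1) applies in $\Pi$.

\medskip
(3) A component without vertices is a complete geodesic. It is symmetric about its point nearest to the origin, so (2) applies to it. For the other components, take the positions of the vertices as unknowns. Join adjacent vertices by geodesics, and attach the ends with initial tangents $v(p,e)$.

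The balance conditions form a smooth system with as many equations as unknowns. By \eqref{nondeg}, an element of the kernel of its derivative has $\omega=0$, and hence $\xi_p=0$ at every vertex. The implicit function theorem gives the family. Embeddedness persists, by Lemma~\ref{ends} and because the asymptotic directions are distinct.
\end{proof}

\end{document}
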